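\documentclass[12pt]{amsart}
\usepackage{enumerate}
\usepackage{amssymb}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adm}{adm}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}

\title{The first-order theory of the Calkin algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Second-order arithmetic is interpreted in the first-order theory of the Calkin algebra, and this theory can therefore be changed by forcing. The Fredholm index is first-order definable, so the unilateral shift and its adjoint have different types.
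\end{abstract}

\maketitle

\section{Introduction}

Let $\cQ=\cL(\cH)/\cK(\cH)$ be the Calkin algebra of a separable infinite dimensional Hilbert space. Phillips and Weaver built outer automorphisms of $\cQ$ from the continuum hypothesis \cite{PW}, and Farah showed that the open colouring axiom excludes them \cite{Fa:inner}. Much less is known about the first-order theory of $\cQ$, which records the numbers obtained from norms of $*$-polynomials by taking suprema and infima over the unit ball. We consider two open problems about this theory; see \cite{Fa:ICM}, \cite{FGVV}, \cite{FH} for this circle of questions. The first asks whether the theory of $\cQ$ can itself be changed by forcing. The second asks whether the unilateral shift and its adjoint have the same type in $\cQ$, or equivalently, whether they are conjugate under an automorphism of some ultrapower of $\cQ$. It grew out of the corresponding question of Brown, Douglas and Fillmore about $\cQ$ itself \cite{BDF}.

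Forcing cannot change the theory of a separable operator algebra, although such a theory may be uncomputable \cite{GH}. By Ghasemi's Feferman--Vaught theorem \cite{Gh}, it cannot change the theory of $\ell^\infty(A)/c_0(A)$ for separable $A$ either. Farah and Hirshberg proved that $\cQ$ is not countably homogeneous \cite{FH}, so types in $\cQ$ do not determine orbits under automorphisms. Farah used Kazhdan's property (T) to distinguish $\cQ$ from the corona of $\mathcal{O}_\infty\otimes\cK$ \cite{Fa:T}. We know of no earlier proof that the theory of $\cQ$ is even undecidable. The closest analogue of our main result is the work of Shelah and Truss on quotients of infinite symmetric groups \cite{ST}.

Our argument bears some resemblance to that of Dadarlat's embedding theorem for residually finite dimensional algebras \cite{Dad}. His proof compares finite dimensional representations through their K-homology classes, uses finite generation to relate an infinite sequence of such classes to a fixed one, and discards compact errors far out in an infinite amplification. We work with a tower of finite dimensional representations of a group with property (T). A single relation forces all the classes attached to the tower to agree. The class at the bottom is the index of a given unitary. Far up the tower, where compact errors are invisible, the same class is a multiplicity and so has a sign. The algebras involved are not exact, and a spectral gap supplies the uniformity that exactness provides in \cite{Dad}.

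The use of Kazhdan projections to detect finite dimensional representations at infinity is due to Wassermann \cite{Wa}. Manuilov and Thomsen extended it to asymptotic representations \cite{MT}. We also borrow a device from the constructions of non-approximable groups and algebras found in 2026, namely conjugating a Kazhdan group onto a proper subgroup of itself and comparing Kazhdan projections; compare \cite{Oz}, \cite{Pinke}.

\begin{theorem}\label{main}
There is an algorithm which assigns to each sentence $\Phi$ of second-order arithmetic a first-order sentence $\Phi^*$ in the language of unital $C^*$-algebras, whose value in $\cQ$ is $0$ if $\Phi$ is true and $1$ if $\Phi$ is false. There is such an algorithm for $\cL(\cH)$ as well. If every real number is constructible, then adding one Cohen real changes the first-order theories of both algebras.
\end{theorem}

The integers are represented by Fredholm indices, and the first step is to define their order.

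\begin{theorem}\label{index}
There is a first-order formula whose value at a unitary $w\in\cQ$ is $0$ if $\ind w\leq 0$ and $1$ if $\ind w>0$. Unitaries of different indices, such as the unilateral shift and its adjoint, have different types in $\cQ$.
\end{theorem}

Together with a uniqueness theorem, this determines the types of all separable nuclear subalgebras. As in \cite{Dad}, the universal coefficient theorem is not needed.

\begin{corollary}\label{nuclear}
Two unital embeddings of a separable unital nuclear $C^*$-algebra into $\cQ$ have the same type if and only if they are approximately unitarily equivalent.
\end{corollary}

\section{Preliminaries}

Formulas are built from norms of $*$-polynomials by applying continuous functions and taking suprema and infima over the unit ball. Two tuples have the same \emph{type} if every formula takes the same value on both. A \emph{predicate} is a uniform limit of formulas. In writing a predicate one may use matrices of a fixed size and continuous functional calculus. One may also quantify over solutions of weakly stable relations, such as self-adjoint contractions, isometries, and square or rectangular unitary matrices \cite[Ch.~3--4]{FHL}. The formulas approximating these operations come from explicit estimates valid in every unital $C^*$-algebra.

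Suppose that on some set of tuples a predicate takes only the value $0$ and values $\geq\ep$. Approximate it within $\ep/3$ by a formula with rational data and compose with a piecewise linear function. The result is a $[0,1]$-valued formula which equals $0$, respectively $1$, on those tuples. We call it a \emph{rounding} of the predicate.

We view $M_k(\cQ)$ as the Calkin algebra of $\cH^k$. If $a\in M_k(\cQ)$ is left invertible, then every lift $T$ of $a$ has closed range and finite dimensional kernel. Put
\[
n(a)=-\ind a=\dim\ker T^*-\dim\ker T\in\Z\cup\{+\infty\}.
\]
The function $n$ is locally constant on left invertible elements, additive under direct sums, and invariant under unitary conjugation.

The group $\Gamma=\Z^3\rtimes SL_3(\Z)$ is finitely presented and has property (T) \cite[\S1.7]{BHV}. Fix a finite presentation $\langle\Sigma\mid R\rangle$ and let $F$ be the free group on $\Sigma$. For contractions $a=(a_s)_{s\in\Sigma}$ in a unital $C^*$-algebra set
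\[
\Delta(a)=1-\frac1{|\Sigma|}\sum_{s\in\Sigma}\operatorname{Re}a_s ,
\]
so that $0\leq\Delta(a)\leq2$. By property (T) there is a rational $\kappa\in(0,1]$ such that $\Delta(\rho)$ has spectrum in $\{0\}\cup[\kappa,2]$ for every unitary representation $\rho$ of $\Gamma$. Let $f(t)=\max\{0,1-2t/\kappa\}$. Then $f(\Delta(\rho))$ is the projection onto the $\rho$-invariant vectors.

Let $X_m$ be the set of characters of $\Z^3$ of order exactly $m$, and let $d_m=|X_m|$. Note that $d_m\to\infty$. The group $SL_3(\Z)$ acts transitively on $X_m$ by $(g\chi)(z)=\chi(g^{-1}z)$. Hence
\[
\sigma_m(z,g)\delta_\chi=(g\chi)(z)\,\delta_{g\chi}
\]
defines an irreducible representation of $\Gamma$ on $\ell^2(X_m)$.

For $p\in\{2,3\}$ let $\alpha_p(z,g)=(pz,g)$. These are commuting endomorphisms of $\Gamma$, and the translations in $C_p=\{0,\dots,p-1\}^3$ represent the left cosets of $\alpha_p(\Gamma)$. Suppose that $p\mid m$. Then $X_{pm}$ is the full preimage of $X_m$ under $\chi\mapsto\chi^p$. The isometry $J:\ell^2(X_m)\to\ell^2(X_{pm})$ given by $J\delta_\eta=p^{-3/2}\sum_{\chi^p=\eta}\delta_\chi$ satisfies
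\begin{equation}\label{tower}
\sigma_{pm}(\alpha_p(\gamma))J=J\sigma_m(\gamma),\qquad
\sum_{c\in C_p}\sigma_{pm}(c)JJ^*\sigma_{pm}(c)^*=1 .
\end{equation}
The second identity holds because, for fixed $\eta$, the vectors $\sigma_{pm}(c)J\delta_\eta$ form an orthonormal basis of $\ell^2(\{\chi:\chi^p=\eta\})$.

The \emph{rank} of a vector in a tensor product is the least number of elementary tensors that sum to it. The next estimate is a standard use of the Cauchy--Schwarz inequality; compare \cite{Pisier}.

\begin{lemma}\label{rank}
Let $(U_s)_{s\in\Sigma}$ be contractions on a Hilbert space $K$, and let $\xi\in K\otimes\ell^2(X_m)$ be a unit vector of rank $r$. Then
\[
\langle\Delta(U\otimes\sigma_m)\xi,\xi\rangle\geq\frac\kappa2\Big(1-\frac r{d_m}\Big).
\]
\end{lemma}

\begin{proof}
Write $\xi=\sum_{i=1}^r\lambda_i\,e_i\otimes e_i'$ with $\lambda_i>0$ and orthonormal families $(e_i)$, $(e'_i)$. Let $Y=\sum_i\lambda_i\langle\,\cdot\,,e_i'\rangle e_i'$. Then $\Tr Y^2=1$ and $(\Tr Y)^2\leq r$. For $s\in\Sigma$,
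\begin{align*}
|\langle(U_s\otimes\sigma_m(s))\xi,\xi\rangle|^2
&\leq\sum_{i,j}\lambda_i\lambda_j|\langle U_se_i,e_j\rangle|^2\cdot
\sum_{i,j}\lambda_i\lambda_j|\langle\sigma_m(s)e'_i,e'_j\rangle|^2\\
&\leq\Tr\big(\sigma_m(s)Y\sigma_m(s)^*Y\big).
\end{align*}
The first sum is at most $1$ because $2\lambda_i\lambda_j\leq\lambda_i^2+\lambda_j^2$. Now apply the spectral gap to the conjugation representation on matrices, whose invariant vectors are the scalars. The average over $s$ of the last expression is at most $1-t$, where $t=\kappa(1-r/d_m)$. The lemma follows from $\sqrt{1-t}\leq1-t/2$.
\end{proof}

\begin{definition}\label{pair}
A \emph{pair} $x=(u,v)$ in $M_k(\cQ)$ consists of a homomorphism $u$ from $F$ to the unitary group of $M_k(\cQ)$ and an isometry $v\in M_k(\cQ)$. We identify it with the finite tuple $((u(s))_{s\in\Sigma},v)$. Its \emph{defect} is
\[
\delta(x)=\max\{\|u(r)-1\|,\ \|[u(s),v]\| : r\in R,\ s\in\Sigma\}.
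\]
Fix endomorphisms $\tilde\alpha_p$ of $F$ which lift $\alpha_p$, and put $x^{(p)}=(u\circ\tilde\alpha_p,v)$. For a tuple $y$ of the same length in $M_l(\cQ)$, let $d(x,y)$ be the infimum, over unitaries $w\in M_{l\times k}(\cQ)$, of the largest norm of an entry of the tuple $wxw^*-y$. Finally set
\[
P_m(x)=f(\Delta(u\otimes\sigma_m)),\qquad
W_m(x)=1-P_m(x)+P_m(x)(v\otimes1)P_m(x).
\]
When $W_m(x)$ is left invertible we write $\mu_x(m)=n(W_m(x))$.
\end{definition}

\begin{remark}\label{standard}
Clearly $\mu_{x\oplus y}=\mu_x+\mu_y$. If $\delta(x)=0$, then $P_m(x)$ is a projection commuting with $v\otimes1$, so $W_m(x)$ is an isometry.

Let $\pi$ be a representation of $\Gamma$ on a nonzero separable Hilbert space $K$, and let $S$ be the unilateral shift on $\ell^2$. After an identification of $K\otimes\ell^2$ with $\cH$, the image of $(\pi\otimes1,1\otimes S)$ is a pair $x(\pi)$ in $\cQ$ of defect $0$. We have $x(\pi)^{(p)}=x(\pi\circ\alpha_p)$. The obvious lift of $W_m(x(\pi))$ is an isometry whose cokernel is a copy of the space of $(\pi\otimes\sigma_m)$-invariant vectors. Let $K_m$ be the sum of the eigenspaces of $\pi|_{\Z^3}$ for the characters in $X_m$. The map $\sum\xi_\chi\otimes\delta_\chi\mapsto\sum\xi_\chi$ identifies the $\Z^3$-invariant vectors of $\pi\otimes\sigma_m$ with $K_m$, and it is $SL_3(\Z)$-equivariant. Therefore
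\begin{equation}\label{mult}
\mu_{x(\pi)}(m)=\dim K_m^{SL_3(\Z)}.
\end{equation}
\end{remark}

Both theorems rest on the next proposition. Its point is that one tolerance $\ep$ serves for all $m$.

\begin{proposition}\label{robust}
For every sufficiently small $\ep>0$, the following hold for all pairs $x,y$ of defect less than $\ep$.
\begin{enumerate}[(i)]
\item $W_m(x)$ is left invertible for every $m$.
\item If $d(x,y)<\ep$, then $\mu_x=\mu_y$.
\item If $p\in\{2,3\}$, $p\mid m$ and $\delta(x^{(p)})<\ep$, then $\mu_{x^{(p)}}(m)=\mu_x(pm)$.
\item $\mu_x(m)\geq0$ for all but finitely many $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case we rule out a sequence of counterexamples $x_j=(u_j,v_j)$ in $M_{k_j}(\cQ)$, with integers $m_j$, for tolerances tending to $0$.

(i) Let $B_j=M_{k_j}(\cQ)\otimes\cL(\ell^2(X_{m_j}))$. For $r\in R$ we have $\|u_j(r)\otimes\sigma_{m_j}(r)-1\|=\|u_j(r)-1\|\to0$. So $(u_j\otimes\sigma_{m_j})_j$ defines a unitary representation of $\Gamma$ in $\prod B_j/\bigoplus B_j$, and it commutes with the isometry $v=(v_j\otimes1)_j$. In this quotient $(P_{m_j}(x_j))_j$ is a projection commuting with $v$. Hence
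\begin{equation}\label{almost}
\|W_{m_j}(x_j)^*W_{m_j}(x_j)-1\|\to0 .
\end{equation}

(ii) After unitary conjugations, which preserve $\mu$, we may assume that $x_j-y_j\to0$. Then $\|W_{m_j}(x_j)-W_{m_j}(y_j)\|\to0$. By \eqref{almost}, the segment joining these two elements consists of left invertible elements for large $j$. So their indices agree.

(iii) We may assume that $p$ is fixed. Put $W_j=W_{m_j}(x_j^{(p)})$ and $W'_j=W_{pm_j}(x_j)$. Let $J_j$ be the isometry in \eqref{tower} for $m=m_j$. Choose a word $\tilde c\in F$ for each $c\in C_p$, and let
\[
T_j=p^{-3/2}\sum_{c\in C_p}u_j(\tilde c)\otimes\sigma_{pm_j}(c)J_j .
\]
This is the product of the unitary $\sum_cu_j(\tilde c)\otimes\sigma_{pm_j}(c)J_jJ_j^*\sigma_{pm_j}(c)^*$ and the scalar isometry $p^{-3/2}\sum_c1\otimes\sigma_{pm_j}(c)J_j$. Consequently
\[
W''_j=1-T_jT_j^*+T_jW_jT_j^*
\]
is unitarily equivalent to $W_j\oplus1$ and has the same index as $W_j$. As in (ii), it is enough to show that $\|W_j'-W_j''\|\to0$.

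Form the quotient as in (i), now with coefficient spaces $\ell^2(X_{m_j})\oplus\ell^2(X_{pm_j})$, and represent it faithfully on a Hilbert space. We drop the subscript $j$ for the resulting operators. Let $\rho$ and $\rho'$ be the representations of $\Gamma$ coming from $(u_j\circ\tilde\alpha_p)\otimes\sigma_{m_j}$ and $u_j\otimes\sigma_{pm_j}$. Let $P$ and $P'$ be the projections onto their invariant vectors. By \eqref{tower},
\[
\rho'(\alpha_p(\gamma))J=J\rho(\gamma),\qquad\sum_c\rho'(c)JJ^*\rho'(c)^*=1,
\]
and $T=p^{-3/2}\sum_c\rho'(c)J$. If $\xi$ is $\rho$-invariant, then $J\xi$ is fixed by $\alpha_p(\Gamma)$, so $T\xi$ is $\rho'$-invariant. If $\eta$ is $\rho'$-invariant, then $J^*\eta$ is $\rho$-invariant and $\eta=p^{3/2}TJ^*\eta$. Thus $P'=TPT^*$. Since $vT=Tv$, we get $W'=W''$.

(iv) Suppose that each $\mu_{x_j}$ is negative at infinitely many $m$. Lift $u_j(s)$ and $v_j$ to contractions $U_{j,s}$ and $V_j$ on $\cH^{k_j}$. Consider the finitely many errors
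\[
U_{j,s}^*U_{j,s}-1,\quad U_{j,s}U_{j,s}^*-1,\quad r(U_j)-1,\quad V_j^*V_j-1,\quad[U_{j,s},V_j],
\]
where inverses in the word $r\in R$ are read as adjoints. Their essential norms are at most $\delta(x_j)$. So there are finite rank projections $e_j$ such that $\|E_j(1-e_j)\|\to0$ for each error $E_j$ in the list. Now choose $m_j$ with
\[
\mu_{x_j}(m_j)<0\quad\text{and}\quad d_{m_j}\geq j\operatorname{rank}e_j .
\]
Let $\Delta_j=\Delta(U_j\otimes\sigma_{m_j})$ and $Z_j=1-f(\Delta_j)+f(\Delta_j)(V_j\otimes1)f(\Delta_j)$. The operator $Z_j$ lifts $W_{m_j}(x_j)$. Its index is positive, so its kernel is nonzero. Hence $Z=(Z_j)$ has nonzero kernel on the ultraproduct $\mathcal E$ of the Hilbert spaces $\cH^{k_j}\otimes\ell^2(X_{m_j})$ along a free ultrafilter.

Let $\mathcal E_0$ be the closure of the subspace given by bounded sequences $(\xi_j)$ with $\operatorname{rank}\xi_j/d_{m_j}\to0$. It is invariant under every bounded sequence of elementary tensors of operators. So it reduces all the operators under consideration. By Lemma~\ref{rank}, the operator $(\Delta_j)$ is at least $\kappa/2$ on $\mathcal E_0$. Therefore $(f(\Delta_j))$ vanishes there, and $Z$ is the identity on $\mathcal E_0$.

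The range of $(e_j\otimes1)$ lies in $\mathcal E_0$, so all the errors $(E_j\otimes1)$ vanish on $\mathcal E_0^\perp$. On that subspace $(U_j\otimes\sigma_{m_j})$ is a unitary representation of $\Gamma$ and $(V_j\otimes1)$ is an isometry commuting with it. Thus $Z$ is an isometry on $\mathcal E_0^\perp$. It follows that $Z$ is injective, a contradiction.
\end{proof}

Fix a rational $\ep\in(0,1)$ as in Proposition~\ref{robust}. Write $\N=\{1,2,\dots\}$, and for a sequence $\nu$ indexed by $\N$ let $\nu^+(b)=\nu(b+1)$.

\begin{definition}\label{admissible}
For a pair $x$ in $\cQ$ set
\[
\adm(x)=\max\{\delta(x),\ \delta(x^{(2)}),\ \delta(x^{(3)}),\ d(x^{(2)},x)\}.
\]
The pair is \emph{admissible} if $\adm(x)<\ep$. For any pair of defect less than $\ep$ put $\nu_x(b)=\mu_x(2\cdot3^b)$, $b\in\N$.
\end{definition}

If $x$ is admissible and $m$ is even, then $\mu_x(m)=\mu_{x^{(2)}}(m)=\mu_x(2m)$ by (ii) and (iii). Iterating and using (iv), we find that $\mu_x(m)\geq0$. Together with (iii) for $p=3$, this gives
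\begin{equation}\label{key}
\nu_x\geq0\quad\text{and}\quad\nu_{x^{(3)}}=\nu_x^+\qquad\text{for every admissible pair }x .
\end{equation}
Conversely, every sequence of nonnegative integers occurs.

\begin{lemma}\label{existence}
One can assign to each sequence $\nu:\N\to\{0,1,2,\dots\}$ a pair $x[\nu]$ in $\cQ$ such that $\adm(x[\nu])=0$, $\nu_{x[\nu]}=\nu$, and for all $\nu,\nu'$,
\[
d\big(x[\nu]\oplus x[\nu'],\,x[\nu+\nu']\big)=0,\qquad
d\big(x[\nu]^{(3)}\oplus x[\nu'],\,x[\nu^++\nu']\big)=0 .
\]
\end{lemma}

\begin{proof}
For a representation $\pi$ write $\nu_\pi=\nu_{x(\pi)}$. By \eqref{mult} this is additive under countable direct sums, and $\nu_{\pi\circ\alpha_3}=\nu_\pi^+$ by Proposition~\ref{robust}(iii). Call $\pi$ \emph{balanced} if $\pi\circ\alpha_2\cong\pi$. Direct sums, tensor products and composition with $\alpha_3$ preserve this property.

Let $\mathbb Q_2\supset\Z_2$ be the $2$-adic numbers and integers, and let $\mathbf e$ be a character of $\mathbb Q_2$ with kernel $\Z_2$. Define a representation $\theta$ of $\Gamma$ on $L^2(\mathbb Q_2^3)$ by
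\[
(\theta(z,g)\xi)(y)=\mathbf e(z\cdot y)\,\xi(g^{T}y).
\]
Dilation by $p$ shows that $\theta\circ\alpha_p\cong\theta$ for $p=2,3$. The permutation $\chi\mapsto\chi^2$ of $X_{3^b}$ shows that $\sigma_{3^b}$ is balanced. So $\pi_b=\theta\otimes\sigma_{3^b}$ is balanced for $b\in\N$.

We claim that $\nu_{\pi_b}$ is the indicator function of $\{b\}$. The character $z\mapsto\mathbf e(z\cdot y)$ has order a power of $2$, and its order is $2$ precisely on $Y=\frac12\Z_2^3\setminus\Z_2^3$. For $\pi_b$, the space $K_{2\cdot3^c}$ in \eqref{mult} is therefore zero if $c\neq b$, and is $L^2(Y\times X_{3^b})$ if $c=b$. The $SL_3(\Z)$-space $Y\times X_{3^b}$ is an inverse limit of the finite transitive spaces $X_{2^a}\times X_{3^b}\cong X_{2^a3^b}$, $a\geq1$. Its only invariant $L^2$-functions are thus the constants, which proves the claim.

By \eqref{tower} we can write $\sigma_{3^{b+1}}\circ\alpha_3\cong\sigma_{3^b}\oplus\tau_b$ for $b\in\N$. Finite dimensional representations cancel from direct sums, so $\tau_b$ is balanced. Put $\omega_b=\theta\otimes\tau_b$ for $b\in\N$, and $\omega_0=\pi_1\circ\alpha_3$. Then
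\[
\pi_{b+1}\circ\alpha_3\cong\pi_b\oplus\omega_b\qquad(b\in\N).
\]
All the $\omega_b$, $b\geq0$, are balanced, and $\nu_{\omega_b}=0$ by the claim. Let $\omega$ be the direct sum of countably infinitely many copies of each $\omega_b\circ\alpha_3^{\,i}$ with $b,i\geq0$. It is balanced and $\nu_\omega=0$. Moreover it absorbs $\omega$, $\omega\circ\alpha_3$, and any countable direct sum of copies of the $\omega_b$. The pairs
\[
x[\nu]=x\Big(\omega\oplus\bigoplus_{b\in\N}\pi_b^{\oplus\nu(b)}\Big)
\]
therefore have all the required properties.
\end{proof}

\section{Proofs of Theorem~\ref{index} and Corollary~\ref{nuclear}}

For a pair $x$ in $\cQ$ and a unitary $w\in\cQ$, consider the predicate
\[
\lambda(x,w)=\inf_h\big\|W_6(x)-e^{i\pi h}\operatorname{diag}(w,1,\dots,1)\big\|,
\]
where $h$ runs over the self-adjoint contractions in $M_{d_6}(\cQ)$. It has two properties.
\begin{enumerate}[(a)]
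\item If $\delta(x)<\ep$ and $\lambda(x,w)<1$, then $\nu_x(1)=n(w)$.
\item If $\delta(x)=0$ and $\nu_x(1)=n(w)$, then $\lambda(x,w)=0$.
\end{enumerate}
For (a), an element at distance less than $1$ from a unitary is invertible and has the same index. In (b), $W_6(x)$ is an isometry of finite index in a Calkin algebra, hence a unitary. The unitary $W_6(x)\operatorname{diag}(w^*,1,\dots,1)$ has index $0$. So it lifts to a unitary operator and is of the form $e^{i\pi h}$.

\begin{proof}[Proof of Theorem~\ref{index}]
Define
\[
\varphi(w)=\inf_x\,\max\{\adm(x),\lambda(x,w)\},
\]
where $x$ runs over the pairs in $\cQ$. If $n(w)\geq0$, take $x=x[\nu]$ with $\nu(1)=n(w)$. Then (b) gives $\varphi(w)=0$. If $\varphi(w)<\ep$, then by (a) there is an admissible pair $x$ with $n(w)=\nu_x(1)$, and $n(w)\geq0$ by \eqref{key}. A rounding of $\varphi$ is the required formula.

The map $n$ is a homomorphism from the unitary group of $\cQ$ onto $\Z$, and predicates may quantify over unitaries. So every relation definable in $(\Z,+,\leq)$ pulls back to the zero set of a predicate which is $\{0,1\}$-valued on tuples of unitaries. In particular, for each $k\in\Z$ there is such a predicate $\varphi_k$ with $\varphi_k(w)=0$ if and only if $n(w)=k$. Hence the type of a unitary determines its index.
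\end{proof}

\begin{proof}[Proof of Corollary~\ref{nuclear}]
Let $\gamma_0,\gamma_1:A\to\cQ$ be the two embeddings. If they are approximately unitarily equivalent, they have the same type because formulas are continuous and invariant under automorphisms.

Suppose that they have the same type. Then there are an elementary extension $\iota:\cQ\to B$ and an automorphism $\Theta$ of $B$ with $\Theta\iota\gamma_0=\iota\gamma_1$ \cite[\S7]{BBHU}. The algebra $B$ is simple and purely infinite, since this property is axiomatizable \cite{FHL}. Let $w_0\in\cQ$ be the image of the shift. In $\cQ$, every unitary $w$ with $\varphi_1(w)<1$ has the form $e^{i\pi h}w_0$ for a self-adjoint contraction $h$. By elementarity, $\Theta\iota(w_0)$ is a limit of unitaries $e^{i\pi h}\iota(w_0)$. So $\iota$ and $\Theta\iota$ agree on $[w_0]\in K_1(\cQ)$.

We next show that every element of $KK(A,\cQ)$ is a Kasparov product $y\otimes[w_0]$ with $y\in KK^1(A,\mathbb C)$. For a nonseparable second variable, $KK$ is taken as the direct limit over separable subalgebras. Let $C$ be the mapping cone of $\cL(\cH)\to\cQ$. Since $A$ is nuclear, $KK(A,\,\cdot\,)$ has six-term exact sequences for all extensions \cite{Sk}. Also $KK^*(A,\cL(\cH))=0$. Hence the two natural inclusions
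\[
\cK(\cH)\longrightarrow C\longleftarrow C_0(0,1)\otimes\cQ
\]
induce isomorphisms on $KK^*(A,\,\cdot\,)$, and likewise on K-theory. The product map $KK^*(A,\mathbb C)\otimes K_0(D)\to KK^*(A,D)$ is natural in $D$ and bijective for $D=\cK(\cH)$. So it is bijective for $D=C_0(0,1)\otimes\cQ$, as needed.

Writing $[\gamma_0]=y\otimes[w_0]$, we obtain $[\iota\gamma_0]=[\Theta\iota\gamma_0]=[\iota\gamma_1]$ in $KK(A,B)$. We now use the Kirchberg--Phillips uniqueness theorem in the following form \cite[Thms.~B and 9.7]{Gabe}: two unital embeddings of a separable nuclear $C^*$-algebra into a unital simple purely infinite $C^*$-algebra are approximately unitarily equivalent if they have the same $KK$-class. Thus $\iota\gamma_0$ and $\iota\gamma_1$ are approximately unitarily equivalent in $B$. By elementarity, so are $\gamma_0$ and $\gamma_1$ in $\cQ$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

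We first show that one predicate defines every subset of $\N$ as its parameter varies. For $X\subset\N$ let $a_X=x[1_X]$, where $1_X$ is the indicator function of $X$. Given a unitary $w$ and a tuple $a$ of $|\Sigma|+1$ contractions in $\cQ$, let $\psi(w,a)$ be the infimum, over pairs $x_0,\dots,x_4$ and unitaries $w_1,w_3$ in $\cQ$, of the maximum of the following quantities:
\begin{enumerate}[(1)]
\item $\adm(x_i)$ for $0\leq i\leq4$;
\item $d(x_0\oplus x_4,\,a)$;
\item $d(x_i^{(3)}\oplus x_{i-1},\,x_i)$ for $i=1,2,3$;
\item $\varphi_1(w_1)$, $\lambda(x_1,w_1)$, $\lambda(x_2,w)$ and $\lambda(x_3,w_3)$.
\end{enumerate}
We claim that
\begin{equation}\label{sets}
\psi(w,a_X)=0\ \text{ if }n(w)\in X,\qquad\psi(w,a_X)\geq\ep\ \text{ if }n(w)\notin X .
\end{equation}

Suppose that $k=n(w)\in X$. Put $\nu_0=1_{\{k\}}$ and $\nu_4=1_X-\nu_0$. For $i=1,2,3$ put $\nu_i(b)=\sum_{c\geq b}\nu_{i-1}(c)$. These three sequences are finitely supported, and $\nu_i=\nu_i^++\nu_{i-1}$. Moreover $\nu_1(1)=1$ and $\nu_2(1)=k$. Take $x_i=x[\nu_i]$ and unitaries with $n(w_1)=1$ and $n(w_3)=\nu_3(1)$. By Lemma~\ref{existence} and (b), all the quantities (1)--(4) vanish.

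Conversely, suppose that all of them are less than $\ep$, with $a=a_X$. Let $\nu_i=\nu_{x_i}$. By \eqref{key} these sequences take values in $\{0,1,2,\dots,\infty\}$. From Proposition~\ref{robust}(ii), \eqref{key} and (a) we obtain
\begin{gather*}
\nu_0+\nu_4=1_X,\qquad\nu_i=\nu_i^++\nu_{i-1}\quad(i=1,2,3),\\
\nu_1(1)=1,\qquad\nu_2(1)=n(w),\qquad\nu_3(1)<\infty .
\end{gather*}
Then $\sum_b\nu_2(b)\leq\nu_3(1)<\infty$. So $\nu_2$ is finitely supported, and so is $\nu_1\leq\nu_2$. It follows that $\sum_b\nu_0(b)=\nu_1(1)=1$. Since $\nu_0\leq1_X$, we have $\nu_0=1_{\{k\}}$ for some $k\in X$. Hence $\nu_1=1_{\{1,\dots,k\}}$ and $n(w)=\nu_2(1)=\sum_b\nu_1(b)=k$. This proves \eqref{sets}.

We now describe the translation. It suffices to treat sentences about $(\N,+)$ with quantifiers over numbers and over subsets, because multiplication is definable there in the usual way. Indeed, $k\mid l$ if and only if $l$ lies in every set which contains $k$ and is closed under adding $k$. Next, $k^2+k$ is the least common multiple of $k$ and $k+1$. Finally, $(k+l)^2=k^2+2kl+l^2$.

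Let $\beta(w)=\min\{1,\,2\max(\|w^*w-1\|,\|ww^*-1\|)\}$, and let $G$ be the set of contractions $w\in\cQ$ with $\beta(w)<1$. Each $w\in G$ is invertible. Its unitary part is $w\,g(w^*w)$, with $g(t)=\max\{t,1/2\}^{-1/2}$, and has the same index as $w$. Apply the predicates of Section~3 and $\psi$ to unitary parts, and take roundings. We get four $[0,1]$-valued formulas
\[
\mathrm{pos}(w),\quad\mathrm{eq}(w,w'),\quad\mathrm{add}(w,w',w''),\quad\psi_0(w,a).
\]
For arguments in $G$ and $a=a_X$, each equals $0$ or $1$ according as the corresponding statement
\[
n(w)\geq1,\quad n(w)=n(w'),\quad n(w)+n(w')=n(w''),\quad n(w)\in X
\]
is true or false.

A quantifier over tuples $a$ also meets tuples that are not of the form $a_X$. To deal with these, put
\[
\psi_1(w,a)=\inf_{w'}\,\max\{\beta(w'),\,\mathrm{eq}(w,w'),\,\psi_0(w',a)\}.
\]
From here on all quantifiers run over the unit ball. For $w\in G$, the value $\psi_1(w,a)$ depends only on $n(w)$ and $a$; denote it by $t_a(n(w))$. For $a=a_X$ we have $t_a=1-1_X$. The formula
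\[
c(a)=\sup_w\,\min\{1-\beta(w),\,\psi_1(w,a),\,1-\psi_1(w,a)\}
\]
equals $\sup_{k\in\Z}\min\{t_a(k),1-t_a(k)\}$. If $c(a)<1/3$, we say that $a$ is a \emph{code} for the set $\{k\in\N:t_a(k)<1/3\}$. Every $X\subset\N$ has a code with $c(a)=0$, namely $a_X$.

Translate equality and addition by $\mathrm{eq}$ and $\mathrm{add}$. Translate membership by $\min\{1,\max\{0,3\psi_1-1\}\}$. Continue recursively by
\begin{align*}
(\neg\Phi)^*&=1-\Phi^*,&(\exists k\,\Phi)^*&=\inf_w\,\max\{\beta(w),\,\mathrm{pos}(w),\,\Phi^*\},\\
(\Phi\wedge\Psi)^*&=\max\{\Phi^*,\Psi^*\},&(\exists X\,\Phi)^*&=\inf_a\,\max\{\min(1,3c(a)),\,\Phi^*\},
\end{align*}
where $w$ and $a$ are the variables that stand for $k$ and $X$. All these formulas take values in $[0,1]$.

Assign elements of $G$ with $n\geq1$ to the number variables and codes to the set variables. Then $\Phi^*$ is $0$ if $\Phi$ holds for the corresponding numbers and sets, and is $1$ otherwise. This follows by induction on $\Phi$, and only the quantifier steps need comment. A true existential statement has a witness which is a unitary or a tuple $a_X$, and that witness gives the value $0$. If the statement is false, every permitted assignment gives $1$ by the induction hypothesis. Every other assignment gives $1$ through $\beta$, $\mathrm{pos}$ or $\min(1,3c)$. The translation uses only finitely many fixed formulas, so it is algorithmic. This proves the assertion about $\cQ$.

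For a contraction $T\in\cL(\cH)$, the essential norm is given by a formula:
\[
\|T\|_{\mathrm{ess}}^2=\sup_{\|V\|\leq1}\big(1-\|1-V^*T^*TV\|\big).
\]
Indeed, the expression in parentheses is the bottom of the spectrum of $V^*T^*TV$. It is at most $\|T\|_{\mathrm{ess}}^2$, and isometries onto infinite dimensional spectral subspaces of $T^*T$ approach this bound. Contractions in $\cQ$ lift to contractions. So we obtain the translation for $\cL(\cH)$ by replacing each norm in $\Phi^*$ with the essential norm, after rescaling the polynomial to a contraction.

Finally, the statement that every subset of $\N$ is constructible is expressed by a sentence $\Phi_0$ of second-order arithmetic \cite[Ch.~25]{Jech}. If it holds in the ground model, it becomes false once a Cohen real is added. Choose $\kappa$, and then $\ep$, small enough to serve in both models. The roundings depend only on these constants and on explicit estimates, so the same translation is correct in both. The value of $\Phi_0^*$ in the Calkin algebra therefore changes from $0$ to $1$, and the same happens to its translation for $\cL(\cH)$. \qed

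\begin{remark}
The predicate $\varphi$ is existential, so it cannot increase under a unital $*$-homomorphism. Its gap at $0$ persists in ultrapowers. Hence no unital $*$-homomorphism from $\cQ$ into an ultrapower of $\cQ$ sends the shift to its adjoint. We do not know whether Corollary~\ref{nuclear} holds for all separable unital $C^*$-algebras.
\end{remark}

\end{document}
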